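\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pe}[1]{\langle #1\rangle}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}

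\begin{document}

\title[Rank-one perturbations without invariant subspaces]{Rank-one perturbations of block diagonal operators\\ without invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a bounded orthogonal direct sum of $3\times3$ matrices which has a rank-one perturbation with no non-trivial closed invariant subspace. Hence the problem of Halmos and Pearcy on rank-one perturbations of diagonal operators, recently solved in the affirmative, has a negative answer once blocks of size three are allowed. The direct sum may be taken to be an arbitrarily small compact perturbation of any diagonal operator whose eigenvalues form a dense subset of the unit disc. In particular, a perturbation of rank one can destroy every non-trivial invariant subspace of a super-decomposable, essentially normal operator.
\end{abstract}

\maketitle

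\section{Introduction}

Let $N$ be a normal operator on a separable infinite-dimensional complex Hilbert space $\HH$. The spectral theorem provides $N$ with many closed invariant subspaces. Halmos \cite[p.~899]{Ha} asked whether
$$
N+u\otimes v,\qquad (u\otimes v)x=\pe{x,v}u,
$$
always has a non-trivial one, and Pearcy \cite[Problem K]{Pe} singled out the case of a diagonal operator whose eigenvalues are dense in the unit disc $\D$.

Foia\c{s}, Jung, Ko and Pearcy \cite{FJKP} obtained a positive answer for diagonal operators under a summability condition on $u$ and $v$. The condition was relaxed by Fang and Xia \cite{FX} and by Gallardo-Guti\'errez and Gonz\'alez-Do\~na \cite{GG1,GG2}; see also \cite{AC,PY}. The paper \cite{GG3}, which prompted the present one, shows that a large class of trace-class perturbations of diagonal operators admit spectral cuts along many curves and are super-decomposable. The problem has now been settled by Guo, Jiang, Wang and Zhu \cite{GJWZ}: every trace-class perturbation of a normal, or even subnormal, operator has a non-trivial closed invariant subspace.

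On the other hand, the Invariant Subspace Problem on $\HH$ has just been solved in the negative \cite{Cl}; see \cite{Ba,Tao}. It is therefore natural to ask where the positive theory ends. Those counterexamples give little information on this, since they are far from the operators above. For instance, the operators in \cite[Theorem A]{Ba} generate irreducible $C^*$-algebras without non-zero compact operators. So none of them is a compact perturbation of a direct sum of matrices of bounded size, for the algebra would then satisfy a polynomial identity.

The aim of this work is to show that the positive theory ends very close to the diagonal operators.

\begin{maintheorem}
Let $D$ be an operator on $\HH$, diagonal in an orthonormal basis, whose eigenvalues form a dense subset of $\overline\D$, and let $\eps>0$. There exist a partition of the basis into triples, a compact operator $K$ with $\|K\|<\eps$ which is reduced by the span of each triple, and vectors $u,v$ of norm less than $\eps$, such that
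$$
T=D+K+u\otimes v
$$
has no non-trivial closed invariant subspace. In particular, $T$ is a rank-one perturbation of a bounded orthogonal direct sum of $3\times3$ matrices.
\end{maintheorem}

By \cite{GJWZ}, the blocks cannot have size one and $K$ cannot be of trace class. We do not decide the case of blocks of size two.

Our starting point explains the number three. For distinct $\lambda_0,\lambda_1,\lambda_2$ and $\eta>0$, the lower left entry of $f(B)$, where
$$
B=\begin{pmatrix}\lambda_0&0&0\\ \eta&\lambda_1&0\\0&\eta&\lambda_2\end{pmatrix},
$$
is $\eta^2$ times the second divided difference of $f$. A function on a disc with bounded second divided differences is holomorphic. By duality, a measure which nearly annihilates the holomorphic functions can be written as $f\mapsto\pe{f(B)a,b}$, with $B$ a direct sum of such matrices and $a,b$ \emph{small}. A diagonal matrix would instead require $\|a\|\|b\|$ to be at least the total variation of the measure.

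The final argument follows a scheme due to \cite{Cl}. One repeatedly doubles a nilpotent Jordan block, links the two copies by a tiny perturbation while polynomials still act almost independently on them, and averages over the resulting binary tree. Properties (c) and (d) of Theorem~\ref{doubling} correspond to the tower conditions of \cite[Definition 2.1]{Ba}, and our quantity $R$ is a version of the ``reach'' of \cite{Tao}. That scheme cannot be used directly for a compact perturbation of a normal operator, because it produces infinitely many orthogonal copies of a non-normal matrix. Here the copies are only subquotients, and they are measured in an auxiliary norm. The new work is to realize them with a single rank-one perturbation, and to prove that the surrounding space cannot create invariant subspaces.

In Section~\ref{sec2} we construct rational functions with a single zero whose residues can be grouped in threes at small cost. In Section~\ref{sec3} we use them as perturbation determinants, in order to move eigenvalues while keeping track of a chain of invariant subspaces. Section~\ref{sec4} realizes strict contractions as subquotients. Section~\ref{sec5} contains the inductive step, and the Main Theorem is proved in Section~\ref{sec6}.

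\section{Divided differences and rational functions with a single zero}\label{sec2}

This section contains the function theory needed later. All measures are complex and finitely supported, and $\|\rho\|$ is the total variation of $\rho$.

A \emph{tuple} is an ordered set $\tau$ of one, two or three distinct complex numbers. Its divided difference is the measure
$$
[\tau]=\sum_{s\in\tau}\ \prod_{s'\in\tau\setminus\{s\}}(s-s')^{-1}\,\delta_s .
$$
A \emph{decomposition} of a measure $\nu$ is a finite sum $\nu=\sum_\tau(c_\tau[\tau]+\rho_\tau)$ with $\rho_\tau$ supported on $\tau$. Its \emph{cost} is $\sum_\tau(|c_\tau|+\|\rho_\tau\|)$.

Fix $0<\eta<1$. For $\tau=(\lambda_0,\dots,\lambda_j)$ let $B_\tau$ be the lower bidiagonal matrix with diagonal $\tau$ and subdiagonal entries $\eta$. Then $\pe{f(B_\tau)e_0,e_i}=\eta^i[\lambda_0,\dots,\lambda_i]f$, and Newton's interpolation formula expresses each $\delta_{\lambda_i}$ through these functionals. Hence a decomposition of cost $\gamma$ yields vectors $a,b$ such that
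\begin{equation}\label{realize}
\nu(f)=\pe{f(B)a,b},\qquad B=\bigoplus_\tau B_\tau,\qquad \|a\|^2,\|b\|^2\le C\gamma\eta^{-2},
\end{equation}
for every function $f$. Here $C$ depends only on a bound for the diameters of the tuples.

For an open disc $\Omega$, let $\mathcal B(\Omega)$ be the set of functions $f$, continuous on $\overline\Omega$ and holomorphic on $\Omega$, with $|[\tau]f|\le1$ for all tuples in $\overline\Omega$. Put $\|\nu\|_\Omega=\sup\{|\nu(f)|:f\in\mathcal B(\Omega)\}$.

\begin{lemma}\label{duality}
Let $\nu$ be a measure on an open disc $\Omega$, let $\Omega_0$ be a dense subset of $\Omega$, and let $c>\|\nu\|_\Omega$. Then $\nu=\sum c_\tau[\tau]$ with $\sum|c_\tau|<c$, where each atom of $\nu$ outside $\Omega_0$ occurs in exactly one tuple and all other points of the tuples lie in $\Omega_0$.
\end{lemma}

\begin{proof}
Since $\delta_s=\delta_{s'}+(s-s')[s,s']$, the atoms can be moved into $\Omega_0$ at arbitrarily small cost. So suppose that $\nu$ is supported in $\Omega_0$. The infimum of $\sum|c_\tau|$ over representations by tuples in $\Omega_0$ is a seminorm on such measures. By the Hahn--Banach theorem, its value at $\nu$ is $\nu(f)$ for some function $f$ on $\Omega_0$ with $|[\tau]f|\le1$ for all tuples in $\Omega_0$. Being Lipschitz, $f$ extends to $\overline\Omega$ with the same bounds. The inequality $|[z,w]f-[z,w']f|\le|w-w'|$ shows that $f$ is complex differentiable. Thus $f\in\mathcal B(\Omega)$.
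\end{proof}

The tuples in a decomposition usually share points. The next lemma will allow us to separate them.

\begin{lemma}\label{split}
For each $k\ge2$ there is $C_k$ with the following property. If $L\ge2$, $a\in\C^k$, $\sum a_i=0$ and $\max|a_i|\le L$, then there are distinct $t_1,\dots,t_k\in\C$ such that
$$
|t_i|\le L^{C_k},\qquad \Big|\prod_{j\ne i}(t_i-t_j)^{-1}-a_i\Big|<\frac1L\qquad(1\le i\le k).
$$
\end{lemma}

\begin{proof}
Let $\Phi_i(t)$ be the product in the statement, that is, the residue at $t_i$ of $1/Q$, where $Q=\prod(z-t_j)$. The rational map $\Phi$ takes values in the hyperplane $\sum a_i=0$. Suppose that its differential at $t$ annihilates $\dot t$. Differentiating $1/Q=\sum\Phi_i/(z-t_i)$ gives $\sum\Phi_i\dot t_i(z-t_i)^{-2}=O(z^{-k-1})$ at infinity. Hence $\sum\Phi_i\dot t_i(z-t_i)^{-1}$ is $O(z^{-k})$, so it is a multiple of $1/Q$, and all the $\dot t_i$ are equal. Thus $\Phi$ has rank $k-1$ and, being rational, has dense image in the hyperplane.

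By compactness, for each $L$ some finite bound on $\max|t_i|$ works for all admissible $a$. The infimum of these bounds is a non-decreasing function of $L$, and it is semialgebraic by the Tarski--Seidenberg theorem. Such a function grows at most polynomially \cite[Proposition 2.6.1]{BCR}.
\end{proof}

\begin{theorem}\label{rational}
Let $\Omega$ be an open disc with centre $\lambda$, and let $w$ be holomorphic and zero-free near $\overline\Omega$. Let $F=\pi/\chi$, where $\pi,\chi$ are coprime monic polynomials, the zeros of $\pi$ lie in $\Omega$, and the zeros of $\chi$ are simple and avoid $\partial\Omega\cup\{\lambda\}$. For every $\gamma>0$ there is a monic polynomial $q$, coprime to $(z-\lambda)\chi$ and with simple zeros within distance $\gamma$ of $\Omega$, such that
$$
G=\frac{(z-\lambda)^N}{\chi q},\qquad N=\deg(\pi q),
$$
has the following properties.
\begin{enumerate}
\item[(i)] At each zero of $\chi$, the residues of $G$ and $F$ differ by less than $\gamma$.
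\item[(ii)] The measure $\sum_{q(s)=0}\Res_s(wG)\,\delta_s$ has a decomposition of cost less than $\gamma$ whose tuples form a partition of the zeros of $q$.
\end{enumerate}
\end{theorem}

\begin{proof}
After an affine change of variable, $\Omega=\D$ and $\lambda=0$. Write $\chi=\chi_0\chi_1$, where $\chi_0$ collects the zeros in $\D$. Put $\phi=wF$ and $\nu_0=\sum_{\chi_0(p)=0}(\Res_p\phi)\,\delta_p$. We write $\oint_I$ for the complex line integral over an arc $I$ of the unit circle, normalized so that $1/z$ has integral $1$ over the whole circle.

\emph{Step 1: a list of tuples.} Let $k$ be so large that $r=1-1/k$ exceeds the moduli of the zeros of $\chi_0$. The $k$-th roots of unity divide the circle into $k$ half-open arcs. For each arc $I$ choose distinct points $\alpha_I,\beta_I$ in $\{0<|z|<r\}$ within $3/k$ of $I$. Let $\Lambda_If$ be the affine function interpolating $f$ at these points, and define
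$$
\nu_1(f)=\sum_I\oint_I(\Lambda_If)\,\phi .
$$
If $f\in\mathcal B(\D)$, then $|f-\Lambda_If|=O(k^{-2})$ on $I$. By the residue theorem, $\|\nu_1-\nu_0\|_\D=O(k^{-2})$. Lemma~\ref{duality} gives
\begin{equation}\label{fixed}
\nu_1-\nu_0=\sum c_\tau[\tau],\qquad\sum|c_\tau|=O(k^{-2}),
\end{equation}
with tuples in $\{0<|z|<1,\ |z|\ne r\}$.

Now fix $k$ and let $n=km\to\infty$. Let $\zeta_j$ be the $n$-th roots of unity. In Step 2 we shall choose points $\omega_j=\zeta_j+O(1/n)$. For a given arc $I$, relabel the roots of unity in it consecutively as $\zeta_0,\dots,\zeta_{m-1}$, and put $z_j=r\zeta_j$ for $j<m$, $z_m=\alpha_I$ and $z_{m+1}=\beta_I$. Our list consists of
\begin{itemize}
\item for each arc, the tuples $(\omega_j,z_j,z_{j+1})$ and $(z_j,z_{j+1},z_{j+2})$, $0\le j<m$, and the singletons $(\alpha_I)$, $(\beta_I)$;
\item the tuples in \eqref{fixed};
\item a \emph{marked} singleton $(p)$ for each zero $p$ of $\chi_0$.
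\end{itemize}
Call the points other than the $\omega_j$ \emph{inner}, and let $k_s$ be the number of occurrences of an inner point $s$. By adding singletons we arrange that $k_s=5$ for every $s=r\zeta_j$, and that $k_s\ge2$ for the remaining inner points. These remaining points and their multiplicities do not depend on $n$. Therefore
$$
Q_n:=\prod_s(z-s)^{k_s}=(z^n-r^n)^5Q_0
$$
for a fixed polynomial $Q_0$ divisible by $\chi_0$.

\emph{Step 2: the outer poles.} Let $g=z^N\chi_0/(\pi Q_n)$, with $N$ chosen so that $g\sim z^n$ at infinity. Then
$$
g=z^nh(z)\,(1-r^n/z^n)^{-5}
$$
for a fixed rational function $h$ with $h(\infty)=1$. Let $b+1$ be the polynomial part of $g$, so that $b$ is monic of degree $n$, and put
$$
G_0=\frac{z^N}{\chi_1Q_nb}=F\,\frac gb .
$$
Choose $r<r_1<r_2<1$ with all zeros of $\pi Q_0$ in $|z|<r_1$. Cauchy's formula on $|z|=r_1$ gives $b=g-1+O(r_1^n)$ for $|z|\ge r_2$. By the maximum principle, $b=-1+O(r_2^n)$ for $|z|\le r_2$.

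Write $h=e^\psi$ on $|z|\ge r_1$. Uniformly in $j$, and locally uniformly in $t\in\C$,
$$
b(\zeta_je^{t/n})=e^{t+\psi(\zeta_j)}-1+o(1).
$$
By Rouch\'e's theorem, $b$ has a zero $\omega_j=\zeta_j\exp\big((-\psi(\zeta_j)+o(1))/n\big)$, and $\omega_jb'(\omega_j)=n(1+o(1))$. These $n$ points are distinct because $\psi$ is uniformly continuous, so they are all the zeros of $b$. Since $g(\omega_j)=1+o(1)$,
\begin{equation}\label{mj}
m_j:=\Res_{\omega_j}(wG_0)=\frac{\zeta_j\phi(\zeta_j)+o(1)}n .
\end{equation}

\emph{Step 3: the coefficients.} On a given arc, let $L_j$ interpolate $f$ affinely at $z_j,z_{j+1}$, so that $L_m=\Lambda_If$. We have
\begin{align*}
f(\omega_j)-L_j(\omega_j)&=(\omega_j-z_j)(\omega_j-z_{j+1})\,[\omega_j,z_j,z_{j+1}]f,\\
L_l(z)-L_{l+1}(z)&=(z-z_{l+1})(z_l-z_{l+2})\,[z_l,z_{l+1},z_{l+2}]f .
\end{align*}
All these points lie in a set of diameter $O(1/k)$, and $\sum_l|z_l-z_{l+2}|=O(1/k)$. Telescoping, we write $f(\omega_j)-\Lambda_If(\omega_j)$ as a combination of listed divided differences of cost $O(k^{-2})$. Multiply by $m_j$ and sum over all $j$ and all arcs. By \eqref{mj}, the measure $f\mapsto\sum m_j\Lambda_If(\omega_j)$, which is carried by the points $\alpha_I,\beta_I$, tends to $\nu_1$. Together with \eqref{fixed} this gives an identity
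\begin{equation}\label{ideal}
\sum_jm_j\delta_{\omega_j}=\sum_{\tau\text{ in the list}}c_\tau[\tau],
\end{equation}
in which the marked singletons contribute $\nu_0$ and the other terms have total cost at most $Ck^{-2}+o(1)$, with $C$ independent of $k$. We suppose $k$ chosen so that $Ck^{-2}<\gamma/2$.

Let $a_{s,1},\dots,a_{s,k_s}$ be the masses which the terms of \eqref{ideal} give to the occurrences of an inner point $s$. Their sum is zero. They are $O(n^2)$, because each inner point is at distance at least $c/n$ from all other points of the list.

\emph{Step 4: separating the poles.} Put $\kappa_s=\lim_{z\to s}(z-s)^{k_s}wG_0$, which is non-zero. On the circle $|z-s|=n^{-2}$ we have $|1-r^n/z^n|\ge c/n$ and $|b|\ge1/2$. Hence $|\kappa_s|\le n^{O(1)}r_2^n$, uniformly in $s$.

Apply Lemma~\ref{split} to $(a_{s,i})_i$ with $L=n^3$. Translate the resulting points $t_{s,i}$ so that the one belonging to a marked singleton, if there is one, is $0$. Replace the $i$-th occurrence of $s$ by
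$$
s_i=s+\kappa_s^{1/(k_s-1)}t_{s,i},
$$
using the same root for all $i$. The new points are distinct, and $|s_i-s|\le e^{-cn}$ for some $c>0$. Let $\widetilde Q_n=\prod_{s,i}(z-s_i)$ and $q=b\widetilde Q_n/\chi_0$. Then $N=\deg(\pi q)$ and $G=G_0Q_n/\widetilde Q_n$.

The function $wG\prod_i(z-s_i)$ is $w$ times a product of $O(n)$ linear factors or their inverses, whose zeros are at distance at least $c/n$ from $s$. Its value at $s_i$ is therefore $\kappa_s(1+O(n^2e^{-cn}))$. It follows that
$$
\Res_{s_i}(wG)=a_{s,i}+O(n^{-3}),\qquad\text{and similarly}\qquad \Res_{\omega_j}(wG)=m_j+O(n^{-3}).
$$
The masses of $c_\tau[\tau]$ change by exponentially small amounts when its points are moved. There are $O(n)$ tuples, so all these discrepancies can be put into measures $\rho_\tau$ of total variation $O(n^{-2})$ altogether. The unmarked tuples now give (ii), and the marked ones give (i) at the zeros of $\chi_0$. At the zeros of $\chi_1$ we have $G/F=(g/b)(Q_n/\widetilde Q_n)\to1$, which completes the proof.
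\end{proof}

\section{Moving eigenvalues by small extensions}\label{sec3}

It is classical that, after adding a suitable normal summand, eigenvalues can be moved a long way by a perturbation of small norm; see \cite{He}. In this section we do so by altering slightly one given rank-one perturbation. Until Section~\ref{sec6}, all operators act on finite-dimensional spaces. A \emph{Riesz subspace} of an operator is a sum of some of its root spaces.

\begin{definition}
A \emph{system} $(A,u,v)$ consists of a Hilbert space $H$, decomposed orthogonally into \emph{blocks} of dimension at most three, an operator $A$ reduced by every block, and vectors $u,v\in H$. We always write $T=A+u\otimes v$. The system is \emph{regular} if $A$ has simple eigenvalues and $\sigma(A)\cap\sigma(T)=\varnothing$.

An \emph{$\eps$-extension over $U\subset\C$} is a system $(\widetilde A\oplus B,u',v')$ on a space $H'=H\oplus H^+$, whose blocks include those of $H$, such that
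$$
\|\widetilde A-A\|,\quad\|u'-u\|,\quad\|v'-v\|,\quad\|B-D\|\ <\ \eps
$$
for some normal operator $D$ on $H^+$, reduced by the new blocks, with $\sigma(D)\subset U$.
\end{definition}

An $\eps'$-extension of an $\eps$-extension is an $(\eps+\eps')$-extension, and $\|T'-T\oplus D\|=O(\eps)$. Let $P$ be the orthogonal projection of $H'$ onto $H$. A subspace $M'\subset H'$ is an \emph{$\eps$-lift} of $M\subset H$ if $\|P_{M'}P-P_M\|<\eps$. Lifts compose in the same way as extensions. For unit vectors, the definition gives
\begin{equation}\label{lift}
\begin{gathered}
x\in M'\Rightarrow\dist(Px,M)<\eps,\qquad y\perp M'\Rightarrow\|P_My\|<\eps,\\
x\in M\Rightarrow\dist(x,M')<\eps .
\end{gathered}
\end{equation}

The characteristic polynomials of a system satisfy
\begin{equation}\label{det}
\Delta(z):=\frac{\chi_T(z)}{\chi_A(z)}=1-\pe{(z-A)^{-1}u,v},\qquad (z-T)(z-A)^{-1}u=\Delta(z)u .
\end{equation}
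If $u$ is cyclic for $A$, then $v\mapsto\chi_T$ is a real-affine bijection onto the monic polynomials of degree $\dim H$. This is the familiar pole placement theorem, and it holds for any matrix $A$. In a regular system $\Delta$ has a pole at every eigenvalue of $A$. Hence $u$ is cyclic for $A$ and for $T$, and $v$ is cyclic for $A^*$. Differentiating the second identity in \eqref{det} at the zeros of $\Delta$ and counting dimensions, we obtain for every divisor $\theta$ of $\chi_T$
\begin{equation}\label{kernels}
\ker\theta(T)=\{(p/\theta)(A)u\},\qquad\ker\theta(T)^*=\{(p/\theta)(A)^*v\},
\end{equation}
where $p$ runs through the polynomials of degree less than $\deg\theta$.

\begin{theorem}\label{sweep}
Let $(A,u,v)$ be a system, $U$ a connected open set and $\lambda\in U$. Let $M_1\subset\dots\subset M_k$ be Riesz subspaces of $T$ with $\sigma(T|_{M_k})\subset U$. Let $E$ be the Riesz idempotent with kernel $M_k$, and assume that $\lambda\notin\sigma(T|_{\ran E})$. For every $\eps>0$ there is a regular $\eps$-extension over $U$ such that:
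\begin{enumerate}
\item[(i)] each $M_j$ has a $T'$-invariant $\eps$-lift contained in the root space of $T'$ at $\lambda$;
\item[(ii)] the Riesz idempotent $E'$ of $T'$ for $\C\setminus\{\lambda\}$ satisfies $\|E'-E\oplus0\|<\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first describe one move for a regular system. Let $\Omega$ be an open disc with centre $c$ such that $\overline\Omega\subset U$ and $\sigma(A)$ avoids $\partial\Omega\cup\{c\}$. Suppose that
$$
\chi_T=\pi\,\theta_0,\qquad \theta_0=(z-c)^l\rho,\quad l\ge0,
$$
where $\pi$ is a power of $z-\mu$, $\mu\in\Omega\setminus\{c\}$, and $\rho$ has no zeros in $\overline\Omega$. Apply Theorem~\ref{rational} to $F=\pi/\chi_A$ and $w=-1/\rho$. Represent the measure in (ii) of that theorem as in \eqref{realize}, with a small fixed $\eta$. Put
$$
A'=A\oplus B,\qquad u'=u\oplus\theta_0(B)a,\qquad v'=(G/F)(A)^*v\oplus\rho(B)^*b .
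$$
The new function $\Delta'$ and $\theta_0G$ have the same simple poles, the same residues and the value $1$ at infinity. So they are equal, and $\chi_{T'}=(z-c)^{l+N}\rho$. For small $\gamma$ the new system is regular, and the eigenvalue $\mu$ has been moved to $c$.

As $\gamma\to0$, the norm of $B$ stays bounded, $a,b\to0$ and $(G/F)(A)\to I$. By \eqref{kernels}, $\ker\theta(T')$ tends to $\ker\theta(T)$ whenever $\theta\mid\theta_0$, and $\ker\theta(T')^*$ tends to $\ker\theta(T)^*$ whenever $\theta\mid\rho$. Consequently, with arbitrarily small errors:
\begin{itemize}
\item $\ker\theta(T')$ lifts $\ker\theta(T)$ if $\theta\mid\theta_0$;
\item $\ran\theta(T')$ lifts $\ran\theta(T)$ if $\theta\mid\rho$;
\item the Riesz idempotents at the zeros of $\rho$ are the old ones, extended by zero.
\end{itemize}

We turn to the theorem. Riesz idempotents are stable under small perturbations. Perturbing $A$, then $u$, then $v$, we may assume that the system is regular, that $T$ has simple eigenvalues, and that $\lambda\notin\sigma(A)\cup\sigma(T)$. Refining the chain, we may assume that $M_j$ is spanned by the eigenvectors for $\mu_1,\dots,\mu_j$.

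For $j=1,\dots,k$ in turn, move $\mu_j$ to $\lambda$ through a finite sequence of discs. The first disc contains $\mu_j$, each later one contains the centre of its predecessor, and the last is centred at $\lambda$. Their closures lie in $U$ and avoid the eigenvalues not yet moved, and only the last closure contains $\lambda$. Before each move we adjust the radius and any intermediate centre slightly, so as to avoid the current $\sigma(A)$. The point $\lambda$ never enters $\sigma(A)$.

During these moves, the current lift of $M_i$ with $i<j$ is the kernel of a power of $T-\lambda$. For $i\ge j$ it is $\ran\theta(T)$, where the zeros of $\theta$ are $\mu_{i+1},\dots,\mu_k$ and the eigenvalues on $\ran E$. Both kinds are lifted by every move. When $\mu_j$ has arrived, the lift of $M_j$ is the whole root space at $\lambda$, so the induction continues. The number of moves can be fixed in advance, and hence the total error can be made less than $\eps$.
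\end{proof}

\begin{remark}\label{limit}
Only $M_k$ needs to be a Riesz subspace of $T$ itself. For the other $M_j$ it is enough that arbitrarily close systems have chains of Riesz subspaces arbitrarily close to $M_1\subset\dots\subset M_k$. Indeed, the theorem can be applied to those systems.
\end{remark}

\section{Contractions as subquotients}\label{sec4}

We now show that a strict contraction can be adjoined to a system, together with a small perturbation of any rank, provided that we accept the result as a subquotient. The proof discretizes the standard $H^2$ model of a contraction \cite{SF}.

\begin{proposition}\label{dilation}
Let $(A,u,v)$ be a regular system on $H$, let $S_0$ act on a Hilbert space $\EE$ with $\|S_0\|<1$ and $\sigma(S_0)\cap\sigma(A)=\varnothing$, and let $\eps>0$. Let $\widehat T$ be a cyclic operator on $H\oplus\EE$ sufficiently close to $T\oplus S_0$. Then there are an $\eps$-extension over $\overline\D$ with $\sigma(D)$ $\eps$-dense in $\overline\D$, $T'$-invariant subspaces $\MM\subset\LL\subset H'$, and operators $\Pi:H'\to H\oplus\EE$ and $\Theta:H\oplus\EE\to\LL$ such that:
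\begin{enumerate}
\item[(i)] $\Pi\Theta=I$, $\ \Pi T'=\widehat T\Pi$ on $\LL$, and $\MM=\LL\cap\ker\Pi$;
\item[(ii)] $\|\Pi-I\oplus X\|<\eps$ and $\|\Theta-I\oplus Y\|<\eps$ for some $X,Y$ of norm at most $2$;
\item[(iii)] the spectra of $T'$ on $\MM$ and on $H'/\LL$ lie in $(1+\eps)\D\setminus\sigma(\widehat T)$;
\item[(iv)] there are systems on $H'$, arbitrarily close to the extension, which have nested Riesz subspaces arbitrarily close to $\MM\subset\LL$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\widehat u$ near $u$ and cyclic for $\widehat T$. Then choose $\widehat v$ near $v$ so that $\widehat A=\widehat T-\widehat u\otimes\widehat v$ has simple eigenvalues, none of them in $\sigma(\widehat T)$. The space $\EE$ and the blocks of $H$ are Riesz subspaces of $A\oplus S_0$, and $\widehat A$ is close to this operator. Hence $\widehat A=\Sigma(\widetilde A\oplus S)\Sigma^{-1}$, where $\Sigma$ is close to $I$, $\widetilde A$ is close to $A$ and reduced by its blocks, and $\|S\|<1$.

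Let $g_1,\dots,g_d$ be the images of an orthonormal basis of $\EE$ under $(I-SS^*)^{1/2}$. The map
$$
\Lambda:(H^2)^d\to\EE,\qquad\Lambda(f_1,\dots,f_d)=\sum_if_i(S)g_i,
$$
satisfies $\Lambda\Lambda^*=\sum_jS^j(I-SS^*)S^{*j}=I$. The components of $\Lambda^*x$ are holomorphic for $|z|<1/\|S\|$. Fix $\eta<\eps/2$ with $(1+2\eta)\|S\|<1$, and let $\Omega=(1+\eta)\D$.

Let $\Xi$ be a rotation of the set of $n$-th roots of unity. For $s\in\sigma(S)$ put
$$
\nu_s=\delta_s-\frac1n\sum_{\omega\in\Xi}\frac{\delta_\omega}{1-s\overline\omega}.
$$
By Cauchy's formula, $\|\nu_s\|_\Omega\to0$ as $n\to\infty$. Lemma~\ref{duality} and \eqref{realize} give $\nu_s(f)=\pe{f(B_s)a_s,b_s}$ with $a_s,b_s\to0$. Moreover, $s$ is a simple eigenvalue of $B_s$, and the other eigenvalues avoid $\sigma(S)$ and any prescribed finite set disjoint from $\Xi$. Define
$$
B^\circ=\operatorname{diag}(\omega)_{\omega\in\Xi}\oplus\bigoplus_sB_s,\qquad a=(n^{-1/2})_{\omega}\oplus(a_s)_s,\qquad k_s=\Big(\frac{n^{-1/2}}{1-\overline s\omega}\Big)_\omega\oplus b_s ,
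$$
where $k_s$ vanishes in the summands $B_{s'}$ with $s'\ne s$. Then $f(s)=\pe{f(B^\circ)a,k_s}$ for all $f$. As $n\to\infty$, the Gram matrix of the $k_s$ tends to that of the Szeg\H{o} kernels, and $\|f(B^\circ)a\|\to\|f\|_{H^2}$ for each $f$ holomorphic in $|z|<1/\|S\|$.

Carry this out $d$ times, obtaining $(B^i,a^i,k_s^i)$. We do it so that the spectra of the $B^i$ avoid $\sigma(\widehat T)\cup\sigma(\widetilde A)$ and meet one another only in $\sigma(S)$. To $B^1$ we also add one-dimensional blocks with $\eps$-dense eigenvalues, subject to the same restrictions and outside $\sigma(S)$. On these blocks $a^1$ and the $k_s^1$ vanish. Let $B=\bigoplus B^i$ act on $H^+$, and let $\LL_0$ be the direct sum of the cyclic subspaces of the vectors $a^i$. With $E_s$ the Riesz idempotents of $S$, set
$$
X(x^1,\dots,x^d)=\sum_{i,s}\pe{x^i,k_s^i}E_sg_i,\qquad Yx=\big((\Lambda^*x)_i(B^i)a^i\big)_i\in\LL_0 .
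$$
Since $X$ sends $(f_i(B^i)a^i)_i$ to $\sum f_i(S)g_i$, we have $XB=SX$ on $\LL_0$ and $XY=I$. Also $XX^*\to I$ and $Y^*Y\to I$, so $\|X\|,\|Y\|\le2$ for large $n$. Define
\begin{gather*}
\LL=H\oplus\LL_0,\qquad\Pi=\Sigma(I\oplus X),\qquad\Theta=(I\oplus Y)\Sigma^{-1},\\
A'=\widetilde A\oplus B,\qquad u'=\Theta\widehat u,\qquad v'=\Pi^*\widehat v .
\end{gather*}
This is an $\eps$-extension satisfying (i) and (ii). On $\MM=\LL_0\cap\ker X$ and on $H'/\LL$, the operator $T'$ is induced by $B$. This gives (iii).

Each $s\in\sigma(S)$ is a simple eigenvalue of $B^i$, and $a^i$ has a non-zero component there. So $\LL_0$ contains the whole eigenspace of $B$ at $s$. An eigenvalue $p$ of the quotient $H'/\LL$ thus belongs to only one $B^i$, and it is at most a simple eigenvalue of $A'|_\LL$. Therefore $p$ is not an eigenvalue of $(A'+u''\otimes v'')|_\LL$ for generic $u''\in\LL$ and $v''$. For such vectors near $u',v'$, the space $\LL$ is a Riesz subspace. Finally, $\MM$ is a Riesz subspace of $T'|_\LL$ by (iii), so it is stable under these perturbations. This proves (iv).
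\end{proof}

\section{The doubling step}\label{sec5}

In this section we combine the two constructions into the inductive step. We use the following property of a cyclic nilpotent operator $N$ and any of its invariant subspaces $M$:
\begin{equation}\label{dichotomy}
\pe{N^kx,y}=0\ \text{ for all }k\ge1\quad\Longrightarrow\quad x\in M\ \text{ or }\ y\perp M .
\end{equation}
Indeed, the invariant subspaces form a chain, so if $x\notin M$ then $M$ lies in the span of $Nx,N^2x,\dots$. We also need two facts on interpolation.

\begin{lemma}\label{poly}
Let $\theta\ne0$ and $p$ be polynomials.
\begin{enumerate}
\item[(i)] Suppose that the zeros of $\theta$ lie in a finite union $\Gamma$ of segments issuing from $0$, and that $|p|<\eta$ at these zeros. Then some polynomial $q\equiv p\pmod\theta$ satisfies $\sup_\Gamma|q|<\eta$.
\item[(ii)] Suppose that $\theta(1)\ne0$ and $p(1)=0$, and let $n\ge1$. Then some multiple $q$ of $\theta$ satisfies $q\equiv p\pmod{(z-1)^n}$ and $\sup_\D|q|\le1$.
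\end{enumerate}
\end{lemma}

\begin{proof}
By Mergelyan's theorem, the multiples of $\theta$ are dense among the continuous functions on $\Gamma$ vanishing at the zeros of $\theta$. This gives (i). For (ii), consider the vectors $(q'(1),\dots,q^{(n-1)}(1))$, where $q$ is a multiple of $(z-1)\theta$ bounded by $1$ on $\D$. They form a convex set. The polynomials $(z^m-1)\theta$ show that no non-zero linear functional is bounded on this set. Being also balanced, it is all of $\C^{n-1}$.
\end{proof}

\begin{definition}
A \emph{stage} is a regular system with $T$ nilpotent, together with a second Hilbert space norm $|\cdot|$ on $H$ in which the operator norm $|T|$ is less than $1$. The symbols $\|\cdot\|$ and $\pe{\cdot,\cdot}$, as well as adjoints and orthogonal projections, still refer to the original structure. We put
\begin{gather*}
|y|_*=\sup_{|x|\le1}|\pe{x,y}|,\qquad [x]=\inf_{x=x_1+x_2}(\|x_1\|+|x_2|),\qquad [y]_*=\inf_{y=y_1+y_2}(\|y_1\|+|y_2|_*),\\
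\RR=\{p(T):p(0)=0,\ |p(T)|\le1\},\qquad R(x,y)=\max_{N\in\RR}|\pe{Nx,y}| .
\end{gather*}
\end{definition}

The same symbols are used for the norms of different stages. In the next theorem, $V_\pm x$ and $W_\pm y$ are the components of $x$ and $y$ in two copies of $H$. They may be very large. Property (e) says that they are close to $Px$ and $Py$ whenever the pair $(x,y)$ lies near $H$ and passes finitely many tests by polynomials bounded on $\D$.

\begin{theorem}\label{doubling}
Let a stage on $H$ and $0<\eps<1$ be given. Let $\PP$ be a bounded subset of a finite-dimensional space of polynomials, with $p(1)=0$ and $\sup_{[0,1]}|p|\le1$ for $p\in\PP$. Then there are a stage on $H'$, which is an $\eps$-extension over $\overline\D$ with $\sigma(D)$ $\eps$-dense in $\overline\D$, linear maps $V_\pm,W_\pm:H'\to H$, and a finite set $\QQ$ of polynomials bounded by $1$ on $\D$, such that the following hold for $x,y\in H'$ and $p\in\PP$.
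\begin{enumerate}
\item[(a)] $\frac12\sum_\pm|V_\pm x|^2\le|x|^2$ and $|Px|\le(1+\eps)|x|+\eps\|x\|$. The same inequalities hold for $W_\pm$ and the norms $|\cdot|_*$.
\item[(b)] $|p(T')|\le\max(|p(T)|,1)+\eps$.
\item[(c)] $R'(x,y)\ge\frac12\sum_\pm R(V_\pm x,W_\pm y)-\eps[x][y]_*$.
\item[(d)] If $R'(x,y)=0$, then $|V_-x|\le\eps[x]$ or $|W_+y|_*\le\eps[y]_*$.
\item[(e)] Put $\delta=\eps+\|x-Px\|+\|y-Py\|$. Suppose that $\|x\|,\|y\|\le1$, that $|Px|,|Py|_*\ge6\delta$, and that $|\pe{q(T')x,y}|\le2$ for all $q\in\QQ$. Then
$$
V_\pm x=Px+d\pm e,\qquad W_\pm y=Py+d'\pm e',
$$
where $|e|,|e'|_*\le3\delta$, $\ |d|\,|Py|_*\le25\delta^2$ and $|d'|_*|Px|\le25\delta^2$. Moreover,
$$
|\pe{p(T')x,y}-\pe{p(T)Px,Py}|\le25\delta^2(1+|p(T)|).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
The parameters $J,\eps_1,Z,\eps_2,L,\lambda,\kappa,U,\eps_3$ are chosen in this order. Each is chosen after all objects depending only on the earlier ones have been fixed.

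\emph{Step 1: two copies and their guards.} Choose $J\ge1$ with $2^{-J}\max(|x|,|x|_*)\le\eps\|x\|$ on $H$. Let $h,h',g_{\pm1},\dots,g_{\pm J}$ be an orthonormal basis of $\C^{2J+2}$. Consider the second basis
$$
f_j=g_j+2^{-j}h,\qquad f_{-j}=g_{-j}\quad(1\le j\le J),\qquad \phi_\pm=\frac12\Big(h-\sum_{j=1}^J2^{-j}g_{-j}\pm h'\Big).
$$
Let $Z$ be diagonal in the second basis, with distinct, non-zero and very small eigenvalues, and write $Z\phi_\pm=z_\pm\phi_\pm$. Identify $H$ with $H\otimes h$, and let $\EE=(H,|\cdot|)\otimes h^\perp$ and $S_0=T\otimes I$. The operator $\widehat T=T\otimes I+I\otimes Z$ is cyclic. Its root spaces $H\otimes\phi_\pm$ are the two copies. We call the root spaces $H\otimes f_{\pm j}$ \emph{guards}.

Apply Proposition~\ref{dilation} with accuracy $\eps_1$, obtaining $T_1$ on $H_1$ and $\MM,\LL,\Pi,\Theta$. Let $E_\pm$ be the Riesz idempotents of $T_1$ at $z_\pm$, and put $E=E_++E_-$. Then $\ran E_\pm\subset\LL$, and $\Pi$ maps $\ran E_\pm$ isomorphically onto $H\otimes\phi_\pm$. Define $V_\pm,W_\pm:H_1\to H$ by
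$$
\Pi E_\pm x=V_\pm x\otimes\phi_\pm,\qquad E_\pm=\tfrac12W_\pm^*V_\pm .
$$
Thus $V_\pm W_\pm^*=2I$, and $\frac12W_\pm^*e\equiv\Theta(e\otimes\phi_\pm)$ modulo $\MM$.

For $x,y\in H_1$, let $x_0,x',x_{\pm j}\in H$ be the coordinates of $\Pi x$ along $h,h',g_{\pm j}$. Define $y_0,y',y_{\pm j}\in H$ by $\pe{\Theta(e\otimes h),y}=\pe{e,y_0}$, and likewise for $h'$ and $g_{\pm j}$. Put
$$
x_\circ=x_0-\sum_{j=1}^J2^{-j}x_j,\qquad y_\circ=y_0-\sum_{j=1}^J2^{-j}y_{-j}.
$$
The coordinates of $\Pi x$ along $f_j$, $f_{-j}$, $\phi_\pm$ are $x_j$, $x_{-j}+2^{-j}x_\circ$, $x_\circ\pm x'$. The vector $y$ acts on $\Theta(H\otimes f_j)$ as $y_j+2^{-j}y_0$, and on $\Theta(H\otimes f_{-j})$ as $y_{-j}$. Furthermore,
\begin{equation}\label{VW}
V_\pm x=x_\circ\pm x'\quad(x\in\LL),\qquad W_\pm y=y_\circ\pm y'\quad(y\perp\MM).
\end{equation}

Order the guards as
$$
f_{-1},\ f_{-2},\ \dots,\ f_{-J},\ f_J,\ \dots,\ f_2,\ f_1 .
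$$
Let $\mathcal C$ be the chain of preimages under $\Pi|_\LL$ of the sums of initial segments of guards. Its members are $T_1$-invariant subspaces of $\ker E$, and the smallest is $\MM$. Let $M_\circ$ be the member ending with $f_{-J}$. From the coordinates above and the identity $h=\phi_++\phi_-+\sum2^{-j}f_{-j}$ we get
\begin{equation}\label{middle}
\begin{gathered}
x_0=\tfrac12(V_++V_-)x\quad(x\in\ran E+M_\circ),\\
\Theta e-\tfrac12(W_++W_-)^*e\in M_\circ\quad(e\in H).
\end{gathered}
\end{equation}

\emph{Step 2: the effect of the guards.} Call a pair $x,y$ in the unit ball of $H_1$ \emph{ordered} if, for every $M\in\mathcal C$, either $(I-E)x\in M$ or $y\perp M$. Take an ordered pair and a number $\delta\ge\eps+\|x-Px\|+\|y-Py\|$ with $|Px|,|Py|_*\ge5\delta$. By Proposition~\ref{dilation}(ii), the vectors $x_0,y_0$ are within $\eps_1$ of $Px,Py$. For small $\eps_1$ it also gives
$$
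|x_0|,\ |y_0|_*>4\delta,\qquad |x'|,\ |x_{\pm j}|,\ |y'|_*,\ |y_{\pm j}|_*\le2\delta .
$$

If $x\notin\LL$, then $y$ is orthogonal to the largest member of $\mathcal C$. Hence $y_1+y_0/2=0$, which is impossible. If $y\not\perp\MM$, then $(I-E)x\in\MM$, so all guard coordinates of $\Pi x$ vanish. Hence $x_{-1}+x_0/2=0$, which is again impossible. Therefore \eqref{VW} applies.

Suppose that $x_j\ne0$ for some $j>0$, and take the least such $j$. Then $y$ is orthogonal to the member of $\mathcal C$ ending just before $f_j$. So $y_\circ=y_0$, and $y_{j+1}=-2^{-j-1}y_0$ if $j<J$. This gives $2^{-j}|y_0|_*\le4\delta$, which also holds for $j=J$ by the choice of $J$. Since $|x_\circ-x_0|\le2^{2-j}\delta$, we obtain $|x_\circ-x_0|\,|y_0|_*\le16\delta^2$.

Suppose instead that $y_{-j}\ne0$ for some $j>0$, and take the least such $j$. Then $(I-E)x$ lies in the member ending with $f_{-j}$. So $x_\circ=x_0$, and $x_{-j-1}=-2^{-j-1}x_0$ if $j<J$. In the same way, $|y_\circ-y_0|_*|x_0|\le16\delta^2$.

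Thus both estimates always hold, and one of $x_\circ-x_0$, $y_\circ-y_0$ vanishes. Also,
\begin{align*}
\pe{p(T_1)Ex,y}&=\tfrac12\sum_\pm\pe{p(T+z_\pm)V_\pm x,W_\pm y}\\
&=\pe{p(T)x_\circ,y_\circ}+\pe{p(T)x',y'}+O(\|Z\|),
\end{align*}
with a constant depending only on the given stage and on $\PP$. Take $d=x_\circ-Px$, $e=x'$, $d'=y_\circ-Py$ and $e'=y'$. For small $\eps_1$ and $Z$ we conclude that
\begin{equation}\label{margin}
\begin{gathered}
|e|,\ |e'|_*\le2\delta,\qquad |d|\,|Py|_*,\ |d'|_*|Px|\le17\delta^2,\\
|\pe{p(T_1)Ex,y}-\pe{p(T)Px,Py}|\le21\delta^2(1+|p(T)|).
\end{gathered}
\end{equation}
Since $\delta\ge\eps$, the gap between these constants and those in (e) absorbs any sufficiently small later error.

\emph{Step 3: forcing pairs to be ordered.} By Proposition~\ref{dilation}(iii), (iv) and Remark~\ref{limit}, Theorem~\ref{sweep} applies to the chain $\mathcal C\cup\{\ker E\}$. Use it with the disc $(1+\eps_1)\D$, the target point $1$ and accuracy $\eps_2$. We obtain a regular system with operator $T_2$ on $H_2$. Let $P_1$ be the projection onto $H_1$, and let $O=\ker E'$ be the root space at $1$. Then $T_2-I$ is cyclic and nilpotent on $O$, and $O$ contains invariant lifts $M'$ of the members $M$ of $\mathcal C$.

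As $\eps_2\to0$, we have $E'=E\oplus0+o(1)$ and $T_2E'=T_1E\oplus0+o(1)$. Hence $E'$ splits into Riesz idempotents $E'_\pm=E_\pm\oplus0+o(1)$. Replace $W_\pm^*$ by $E'_\pm W_\pm^*$, and redefine $V_\pm$ by $E'_\pm=\frac12W_\pm^*V_\pm$. The new maps differ by $o(1)$ from the old ones composed with $P_1$. They satisfy $V_\pm W_\pm^*=2I$ and, for all polynomials $p$,
\begin{equation}\label{calculus}
p(T_2)E'=\tfrac12\sum_\pm W_\pm^*p(t_\pm)V_\pm,\qquad t_\pm=T+z_\pm+o(1).
\end{equation}
Below, $C_1$ denotes constants which are independent of $\eps_2$ and of all later parameters.

Suppose that $x,y$ lie in the unit ball of $H_2$ and
\begin{equation}\label{exact}
\pe{(T_2-I)^k(I-E')x,y}=0\qquad(1\le k<\dim O).
\end{equation}
By \eqref{dichotomy}, either $(I-E')x\in M'$ or $y\perp M'$, for each $M\in\mathcal C$. By \eqref{lift} and compactness in the fixed space $H_1$, the pair $(P_1x,P_1y)$ is within $o(1)$ of an ordered pair, uniformly in $x,y$. Also $\pe{p(T_2)x,y}=\pe{p(T_2)E'x,y}$ for $p\in\PP$, because $p(1)=0$. So, if $\delta\ge\eps+\|x-Px\|+\|y-Py\|$ and $|Px|,|Py|_*\ge6\delta$, then \eqref{margin} holds up to small errors with $p(T_2)$ in place of $p(T_1)E$.

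Lemma~\ref{poly}(ii) provides polynomials $q_k$, bounded by $1$ on $\D$, such that
$$
q_k(T_2)=L\,(T_2-I)^k(I-E')\qquad(1\le k<\dim O).
$$
These form $\QQ$. If $L$ is large, compactness in $H_2$ shows that every pair in the unit ball satisfying
\begin{equation}\label{four}
|\pe{q(T_2)x,y}|\le4\qquad(q\in\QQ)
\end{equation}
is as close as we wish to one satisfying \eqref{exact}. So the conclusion of the previous paragraph holds under \eqref{four} as well.

\emph{Step 4: the new norm.} Let $0<\lambda<1$ be close to $1$, and pass to the system with operator $T_3=\lambda T_2$. Let $o_1,\dots,o_n$ be an orthonormal basis of $O$ whose initial segments span the invariant subspaces, and put $l=\dim M'_\circ$. For large $\kappa$ define on $H_2$
$$
|x|^2=\tfrac12\sum_\pm|V_\pm x|^2+\sum_{i=1}^n\kappa^{2(2i-2l-1)}\,|\pe{(I-E')x,o_i}|^2 .
$$
The spaces $\ran E'_\pm$ and $O$ are mutually orthogonal in this norm, and the inequalities for $V_\pm$ and $W_\pm$ in (a) hold. On $O$, the new norm of $T_3-\lambda$ tends to $0$ as $\kappa\to\infty$. With \eqref{calculus}, this gives $|T_3|<1$, and (b) holds for $T_3$ with $\eps/2$.

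We verify the remaining part of (a) on $H_2$. The choice of weights gives
$$
|m|\le\|m\|/\kappa\quad(m\in M'_\circ),\qquad\dist(x,\ran E'+M'_\circ)\le|x|/\kappa\quad(x\in H_2).
$$
By \eqref{middle} and \eqref{lift}, the operator $x\mapsto(P_1x)_0-\frac12(V_++V_-)x$ has norm $o(1)$ on $\ran E'+M'_\circ$ as $\eps_2\to0$. Its norm on $H_2$ is at most $C_1$. Therefore
$$
|Px|\le(1+C_1/\kappa)|x|+(C\eps_1+o(1))\|x\|,
$$
where $C$ depends only on the given stage. Next, by \eqref{middle} and \eqref{lift}, each $e\in H$ lies within $(\eps_1+o(1))\|e\|$ of a vector $\frac12(W_++W_-)^*e+m$, where $m\in M'_\circ$ and $\|m\|\le C_1\|e\|$. The new norm of this vector is at most $(1+C_1/\kappa)|e|$. Pairing with $y$ gives the same estimate for $|Py|_*$.

\emph{Step 5: linking.} Let $\eta>0$ be small compared with $\eps/C_1^2$. Let $\RR_0$ be a finite $\eta$-net of $\RR$ in the operator norm $|\cdot|$. Both can be fixed before $\eps_2$. For $N_\pm=p_\pm(T)\in\RR_0$, with $p_\pm(0)=0$, the operator
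$$
N=\tfrac12\sum_\pm W_\pm^*\,p_\pm(t_\pm-z_\pm)\,V_\pm
$$
is a polynomial in $T_3$, since $\sigma(t_+)$, $\sigma(t_-)$ and $\{1\}$ are disjoint. If $\eps_2$ was small enough, then $|p_\pm(t_\pm-z_\pm)-N_\pm|<\eta$, the spectral radius of $N$ is less than $\eta$, and $0\notin\sigma(T_3)$.

Let $\Gamma$ be the union of the segments joining $0$ to the points of $\sigma(T_3)$. It lies in $\D$, as near to $[0,1]$ as we wish. By Lemma~\ref{poly}(i), each of the finitely many operators $N$ equals $p_N(T_3)$ for a polynomial with $p_N(0)=0$ and $\sup_\Gamma|p_N|<\eta$. Choose a connected open set $U\supset\Gamma$, with closure in $\D$, on which $|p_N|<\eta$ for all $N$ and $|p|<1+\eps/2$ for all $p\in\PP$.

Apply Theorem~\ref{sweep} to $T_3$ and the chain $\ran E'_+\subset H_2$, with this $U$, the target point $0$ and accuracy $\eps_3$. We get a regular system on $H'=H_2\oplus H^+$ with $T'$ nilpotent, and
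\begin{equation}\label{last}
T'=T_3\oplus D^++O(\eps_3),\qquad D^+\text{ normal},\quad\sigma(D^+)\subset U .
\end{equation}
Let $P_2$ project onto $H_2$. Put $|x|^2=|P_2x|^2+\|x-P_2x\|^2$, and extend $V_\pm,W_\pm$ by zero on $H^+$. All the norms on $H'$ are equivalent, with constants independent of $\eps_3$. For small $\eps_3$ we therefore have a stage satisfying (a) and (b), and it is an $\eps$-extension of the required kind.

For (c), note that $|V_\pm x|\le C_1[x]$ and $\|x-P_2x\|\le[x]$, and that the corresponding inequalities hold for $y$. Choose $N_\pm\in\RR_0$ within $\eta$ of operators in $\RR$ whose pairings with $(V_\pm x,W_\pm y)$ equal $R(V_\pm x,W_\pm y)$. By \eqref{last}, $|p_N(T')|\le1+2\eta$ and
$$
\Big|\pe{p_N(T')x,y}-\tfrac12\sum_\pm R(V_\pm x,W_\pm y)\Big|\le(2C_1^2+2)\,\eta\,[x][y]_* .
$$
As $R(V_\pm x,W_\pm y)\le C_1^2[x][y]_*$, this proves (c).

If $R'(x,y)=0$, apply \eqref{dichotomy} to the lift of $\ran E'_+$. The map $V_-$ vanishes on $\ran E'_+$, and $W_+$ vanishes on its orthogonal complement. So \eqref{lift} gives (d).

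Finally, let $x,y$ be as in (e). Since $\|q(D^+)\|\le1$ for $q\in\QQ$, the pair $(P_2x,P_2y)$ satisfies \eqref{four} when $1-\lambda$ and $\eps_3$ are small. For $p\in\PP$, the summand $p(D^+)$ contributes at most $2\delta^2$ to $\pe{p(T')x,y}$. Hence Step 3 yields (e).
\end{proof}

\section{An operator without invariant subspaces}\label{sec6}

We now iterate Theorem~\ref{doubling} and prove the Main Theorem.

\subsection{The construction}
Start with $H_0=\C$, a small number $A_0\ne0$, and small vectors with $u_0\otimes v_0=-A_0$. With $|\cdot|=\|\cdot\|$ this is a stage.

Suppose that the stage on $H_m$ has been constructed, and let $n=\dim H_m$. By Lemma~\ref{poly}(i) with $\theta=z^n(z-1)$, each $T_m^j$ with $1\le j<n$ is represented by a polynomial which vanishes at $1$ and is arbitrarily small on $[0,1]$. Taking linear combinations, we obtain a set $\PP_m$ as in Theorem~\ref{doubling} with $\{p(T_m):p\in\PP_m\}=\RR_m$. Apply that theorem with $\PP=\PP_0\cup\dots\cup\PP_m$ and a number $\eps_m$. It yields the stage on $H_{m+1}$, a normal contraction $D_m$ on $H_{m+1}\ominus H_m$, maps $V^m_\pm,W^m_\pm$, and a finite set $\QQ_{m+1}$. By (d) and compactness, there is $\mu_{m+1}>0$ such that
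\begin{equation}\label{mu}
R_{m+1}(x,y)\ge\mu_{m+1}\quad\text{if}\quad[x],[y]_*\le2\ \text{ and }\ |V_-^mx|,|W_+^my|_*\ge3\eps_m .
\end{equation}

We require $\eps_0\le1/4$ and $\eps_{m+1}\le\eps_m/2$. Let $\HH$ be the completion of $\bigcup H_m$ in the norm $\|\cdot\|$. The vectors $u_m,v_m$ converge to vectors $u,v$. The blocks of the $A_m$ converge to those of a bounded operator $A$. For $T=A+u\otimes v$ and $D_{\ge m}=\bigoplus_{j\ge m}D_j$ we have
\begin{equation}\label{approx}
\|T-T_m\oplus D_{\ge m}\|\le C\eps_m
\end{equation}
with an absolute constant $C$. Since $\eps_m$ is chosen after $H_m$, $\QQ_m$ and $\mu_m$, we may also require, for $m\ge1$, that
\begin{equation}\label{choices}
\begin{gathered}
32\eps_m\le\mu_m,\qquad 16\eps_m\|x\|\le\min(|x|,|x|_*)\quad(x\in H_m),\\
\|q(T)-q(T_m\oplus D_{\ge m})\|\le1\quad(q\in\QQ_m).
\end{gathered}
\end{equation}

\subsection{Absence of invariant subspaces}

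\begin{theorem}\label{transitive}
The operator $T$ has no non-trivial closed invariant subspace.
\end{theorem}

\begin{proof}
Otherwise there are unit vectors $\xi,\zeta$ with $\pe{p(T)\xi,\zeta}=0$ for all polynomials $p$. Let $\xi_m,\zeta_m$ be their projections onto $H_m$. The numbers
$$
\delta_m=\eps_m+\|\xi_{m+1}-\xi_m\|+\|\zeta_{m+1}-\zeta_m\|
$$
are square summable.

Choose $k\ge1$ with $\|\xi_k\|,\|\zeta_k\|\ge1/2$. For $m\ge k$, property (a) and \eqref{choices} give $8\eps_k\le|\xi_k|\le2(|\xi_m|+2\eps_k)$, and likewise for $\zeta$. So $|\xi_m|,|\zeta_m|_*\ge c:=2\eps_k$. By \eqref{choices} we also have $|\pe{q(T_m)\xi_m,\zeta_m}|\le2$ for $q\in\QQ_m$, since $\|q(D_{\ge m})\|\le1$. Thus (e) applies to $(\xi_{m+1},\zeta_{m+1})$ for all large $m$. In particular,
\begin{equation}\label{steps}
V_\pm^m\xi_{m+1}=\xi_m+d_m\pm e_m,\qquad|d_m|\le25\delta_m^2/c,\quad|e_m|\le3\delta_m,
\end{equation}
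and the same holds for $\zeta$, $W^m_\pm$ and $|\cdot|_*$. We shall obtain contradictory bounds for $R_N(\xi_N,\zeta_N)$.

\emph{Upper bound.} Let $N$ be large and $p\in\PP_N$. By (b), $|p(T_m)|\le2$ for all $m\ge N$. By \eqref{approx}, $\pe{p(T_m)\xi_m,\zeta_m}\to\pe{p(T)\xi,\zeta}=0$. Summing the last inequality of (e) over $m\ge N$, and taking the supremum over $p$, we get
\begin{equation}\label{upper}
R_N(\xi_N,\zeta_N)\le75\sum_{m\ge N}\delta_m^2\longrightarrow0\qquad(N\to\infty).
\end{equation}

\emph{Lower bound.} The numbers
$$
\tau_n=\frac{25}c\sum_{m\ge n}\delta_m^2+3\Big(\sum_{m\ge n}\delta_m^2\Big)^{1/2}
$$
decrease to $0$. Fix $n$ so large that \eqref{steps} holds for $m\ge n-1$, that $\tau_n\le1/2$, and that $c-4\tau_{n-1}\ge3\eps_{n-1}$. Let $N>n$, and let $s_n,\dots,s_{N-1}$ be independent symmetric signs. Starting from $x_N=\xi_N$ and $y_N=\zeta_N$, define random vectors in $H_j$ by
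$$
x_j=V^j_{s_j}x_{j+1},\qquad y_j=W^j_{s_j}y_{j+1}\qquad(n\le j<N).
$$
By \eqref{steps},
$$
x_j-\xi_j=\sum_{m=j}^{N-1}V^j_{s_j}\cdots V^{m-1}_{s_{m-1}}(d_m+s_me_m).
$$
By (a), each of these random maps is contractive in mean square. The terms containing $s_me_m$ are martingale differences, and hence orthogonal. Therefore $\Ex|x_j-\xi_j|^2\le\tau_j^2$, and in the same way $\Ex|y_j-\zeta_j|_*^2\le\tau_j^2$. It follows that $\Ex\big([x_j][y_j]_*\big)\le4$. Since $(x_{j+1},y_{j+1})$ is independent of $s_j$, property (c) gives
$$
\Ex R_{j+1}(x_{j+1},y_{j+1})\ge\Ex R_j(x_j,y_j)-4\eps_j .
$$
Summing over $j$, we obtain $R_N(\xi_N,\zeta_N)\ge\Ex R_n(x_n,y_n)-8\eps_n$.

By Chebyshev's inequality, with probability at least $1/2$ both $|x_n-\xi_n|$ and $|y_n-\zeta_n|_*$ are at most $2\tau_n$. On this event $[x_n],[y_n]_*\le2$, and (a) and \eqref{steps} give
$$
|V_-^{n-1}x_n|\ge c-\tau_{n-1}-2\sqrt2\,\tau_n\ge3\eps_{n-1}.
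$$
The same bound holds for $|W_+^{n-1}y_n|_*$. So $R_n(x_n,y_n)\ge\mu_n$ on this event, by \eqref{mu}. Consequently,
$$
R_N(\xi_N,\zeta_N)\ge\frac{\mu_n}2-8\eps_n\ge\frac{\mu_n}4\qquad\text{for all }N>n,
$$
which contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The operator $D'=0\oplus D_{\ge0}$ is diagonal in an orthonormal basis compatible with the blocks, and its eigenvalues form a dense subset of $\overline\D$. The difference $A-D'$ is reduced by the blocks and has norm at most $2\eps_m$ on $H_{m+1}\ominus H_m$. So it is compact. Its norm, and those of $u$ and $v$, are as small as we wish if the initial data and $\eps_0$ are small.

A back-and-forth argument matches the eigenvalue sequences of $D'$ and of the given operator $D$, in such a way that the $j$-th matched pair differs by less than $2^{-j-1}\eps$. Identify the two bases accordingly. Then $K=A-D$ is compact, has norm less than $\eps$, and is reduced by the blocks. Every application of Proposition~\ref{dilation} adds one-dimensional blocks, so the blocks can be regrouped into blocks of dimension exactly three. Theorem~\ref{transitive} completes the proof.
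\end{proof}

We close with the consequence for local spectral theory. Recall that $A$ is \emph{super-decomposable} if, for every open cover $\{U_1,U_2\}$ of $\sigma(A)$, there is an operator $Q$ commuting with $A$ such that the spectra of $A$ on the closed ranges of $Q$ and $I-Q$ lie in $\overline{U_1}$ and $\overline{U_2}$, respectively; see \cite{LN}.

\begin{corollary}
There is a super-decomposable, essentially normal operator on $\HH$, whose root vectors span $\HH$, which has a rank-one perturbation with no non-trivial closed invariant subspace.
\end{corollary}

\begin{proof}
Only the super-decomposability of $A=D+K$ needs proof. By Cramer's rule, the resolvent of a block, or of its restriction to an invariant subspace, has norm $O(d^{-3})$ at distance at least $d$ from its spectrum, uniformly over the blocks and for $d\le1$. Given the cover, choose $d$ so small that every set of diameter at most $6d$ meeting $\sigma(A)$ lies in $U_1$ or in $U_2$. For each block, form the union of the discs of radius $d$ about its eigenvalues, and take the Riesz idempotent for the components contained in $U_1$. These idempotents are uniformly bounded. Their direct sum $Q$ has the required properties, by the same resolvent estimate.
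\end{proof}

\begin{remark}
The proof does not extend to blocks of size two. Lemma~\ref{duality} fails for tuples of at most two points, because $\overline z$ has bounded first divided differences. Nor does the proof give a Schatten class estimate for $K$. In particular, it does not decide whether every Hilbert--Schmidt perturbation of a normal operator has a non-trivial closed invariant subspace.
\end{remark}

\end{document}
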